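\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,a4wide,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{discussion}{Discussion}
\newtheorem{example}{Example}
\newtheorem{assumption}{Assumption}
\allowdisplaybreaks

\def\R{\mathbb{R}}
\def\D{\mathbb{D}}
\def\Cc{\mathcal{C}}
\def\Hc{\mathcal{H}}
\def\Nc{\mathcal{N}}
\def\Vc{\mathcal{V}}
\def\Xc{\mathcal{X}}
\def\Yc{\mathcal{Y}}
\DeclareMathOperator{\dv}{div}
\newcommand{\pf}{\noindent{\it Proof.}\ }
\newcommand{\epf}{\begin{flushright}$\diamondsuit$\end{flushright}}

\title{Identification of the current profile of a plasma equilibrium from a single boundary flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph{Abstract.}
We study the inverse problem of Beretta and Vogelius, which asks whether the normal derivative of one solution of $-\Delta u=f(u)\geq0$, $u|_{\partial\Omega}=0$, determines the nonlinearity $f$. Uniqueness of a general analytic $f$ has so far required a corner in the boundary. We prove it for every $C^{1,\alpha}$ domain, in any dimension $d\geq2$, whose boundary is not real analytic. This includes generic smooth domains, and the flux is only needed near one point. For the Grad--Shafranov equation, two nonanalytic points at different distances from the axis determine both profile functions. The proof treats two competing states and the boundary as the unknowns of one all-at-once system. We also show that the disc is not the only exception: there are strictly convex, noncircular, analytic domains on which a constant and a quadratic profile produce exactly the same flux.\\[1ex]

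\section{Introduction}\label{sec:intro}

The recovery of a nonlinear source term in an elliptic equation from one pair of Cauchy data is a basic task in magnetic confinement fusion. The source is the current density in the plasma, and the data are magnetic measurements at its edge. Reconstructions of this kind have been computed for decades, see \cite{Lao,Blum,BBF}.

Our concern here is whether the data determine the nonlinearity at all. Only one experiment is available, and the state vanishes on the boundary. Thus the measurements are taken on a set where the argument of the unknown function does not vary.

The mathematical study of this question goes back to Beretta and Vogelius \cite{BV1,BV2,BV3}. They considered planar domains with corners. From the behavior of the solution at a corner they recovered the derivatives of the nonlinearity at zero, and hence the nonlinearity itself if it is analytic. For boundaries without corners, the identifiability results known to us concern affine nonlinearities. Vogelius \cite{Vogelius} showed, for a class of convex domains other than discs, that at most finitely many of these fit a given flux. Further results on the affine case are due to Dalmasso \cite{Dalmasso} and to Demidov and Moussaoui \cite{DM}. To our knowledge, two questions have remained open. Is a general analytic nonlinearity identifiable on domains with smooth boundary? Is the disc the only smooth convex planar domain on which it is not?

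We answer both questions. Identifiability holds as soon as a $C^{1,\alpha}$ boundary fails to be analytic at one point, even if it is of class $C^\infty$ (Proposition~\ref{prop:unique} and Corollary~\ref{cor:app}). Among analytic convex domains there are exceptions other than the disc, already for polynomials of degree two (Proposition~\ref{prop:nonunique}). Both results have counterparts for the toroidal equation.

Our formulation resembles the \emph{all-at-once} approach to the identification of nonlinearities taken by Kaltenbacher and Nguyen \cite{KN}. There, the state is kept as an independent unknown, model and observation are joined into one system, and no parameter-to-state map is formed. In \cite{KN} this leads to regularization methods for evolution equations. In our uniqueness proof, two states with the same data are joined into one system, and the boundary is made an unknown of that system as well. Taken separately, one equation has no boundary condition and the other has one too many. The coupled system nevertheless satisfies a Schauder estimate, and this forces the boundary to be analytic.

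The principle that invisibility implies regularity of a boundary is known from the Pompeiu problem \cite{Williams} and from nonscattering inhomogeneities \cite{CV,SS}. These works use free boundary theory \cite{KiNi,KNS} at points where the source term does not vanish. In our problem the source depends on a second unknown state and may vanish to any finite order along the whole boundary. Dealing with this degeneracy is the main step of the paper.

Several tools are borrowed. The partial hodograph transform is used as in \cite{KiNi,KNS}, and the proof of Lemma~\ref{lem:point} follows the potential theoretic method of \cite{Bers,Han}. Deriving analyticity from the dependence on a translation parameter is an idea found in \cite{Angenent}, which was applied to a degenerate free boundary problem in \cite{KRS}. The counterexample uses the bifurcation technique of Crandall and Rabinowitz \cite{CR}; see \cite{Ruiz} for bifurcation from a ball in a different overdetermined problem.

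\subsection{The inverse problem}

Depending on the geometry of the device, either one or two functions have to be identified.

\paragraph{Application.}
The magnetic flux function $u$ of a straight plasma column with cross section $\Omega\subset\R^2$ satisfies
\begin{equation}\label{straight}
-\Delta u=f(u)\quad\mbox{in }\Omega,\qquad u=0\quad\mbox{on }\partial\Omega .
\end{equation}
In an axisymmetric torus, let $x_1$ be the distance from the axis, so that $\overline\Omega\subset\{x_1>0\}$. Then $u$ solves the Grad--Shafranov equation
\begin{equation}\label{GS}
-\Delta u+\frac1{x_1}\partial_1u=x_1^2f_1(u)+f_2(u)\quad\mbox{in }\Omega,\qquad u=0\quad\mbox{on }\partial\Omega .
\end{equation}
The profiles $f_1$ and $f_2$ describe the pressure and the poloidal current. In both cases $\Omega$ is known and the boundary flux $g=\partial_\nu u$ is measured. The profiles and the state are unknown.

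\begin{remark}[the disc]
A radial solution of \eqref{straight} in a disc has constant flux. The data then consist of a single number and cannot determine $f$. Any uniqueness result must therefore use the shape of $\Omega$.
\end{remark}

Both models are covered by the following formulation, which also allows for partial data.

\paragraph{Inverse Problem.}
Let $\Omega\subset\R^d$, $d\geq2$, be a bounded domain and let $0<\alpha<1$. Let $\Gamma\subseteq\partial\Omega$ be relatively open, and assume that near each point of $\Gamma$ the set $\Omega$ is, after a rotation, the region above a $C^{1,\alpha}$ graph. The known coefficients $a$ and $b$ take values in $\R^K$ and $\R^d$, respectively, and are real analytic near $\overline\Omega$. Let $I$ be an interval of positive length containing $0$.

Given $g$, we seek $f\in C^\infty(I;\R^K)$ and $u\in C^{1,\alpha}_{\rm loc}(\Omega\cup\Gamma)$ with values in $I$ such that
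\begin{equation}\label{IP}
\begin{aligned}
&\Delta u+b\cdot\nabla u+a\cdot f(u)=0&&\mbox{ weakly in }\Omega,\\
&u=0,\quad\partial_\nu u=g&&\mbox{ on }\Gamma .
\end{aligned}
\end{equation}
We call such a pair $(f,u)$ a solution. By elliptic regularity, $u$ is smooth in $\Omega$. No condition is imposed on $\partial\Omega\setminus\Gamma$, so a parameter-to-state map is not available. Equation \eqref{straight} corresponds to $K=1$, $a=1$, $b=0$, and \eqref{GS} to
\[
K=2,\qquad a(x)=(x_1^2,1),\qquad b(x)=(-1/x_1,0).
\]

\subsection{Preliminaries}\label{sec:prelim}

\paragraph*{H\"older spaces.}
We write $\xi=(x',t)\in\R^{d-1}\times\R$ and $B_R^+=\{|\xi|\leq R,\ t\geq0\}$. For $0<\beta<1$, the H\"older seminorm is denoted by $[\,\cdot\,]_\beta$. The space $C^\beta(B_{2\rho}^+)$ is a Banach algebra under the scale invariant norm
\[
|h|_\rho:=\sup|h|+\rho^\beta[h]_\beta .
\]
Scalar sources are brought into divergence form by the operators
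\begin{equation}\label{Ij}
(I_jh)(x',t):=\int_0^1s^{j-1}h(x',st)\,ds,\qquad t^{j-1}h=\dv\bigl(t^j(I_jh)e_d\bigr),\qquad j\geq1 .
\end{equation}
They increase neither $\sup|h|$ nor $[h]_\beta$, on half balls as well as on the half space.

\paragraph*{Schauder estimates.}
Let $M$ be a symmetric matrix field of class $C^\beta$ with eigenvalues in $[\frac12,2]$, and let $c$, $c_0$ be bounded. Suppose that $v\in C^{1,\beta}$ solves
$\dv(M\nabla v)=\dv F+c\cdot\nabla v+c_0v+h$
in a ball of radius $\rho\leq1$. Then
\begin{equation}\label{S1}
\sup|\nabla v|+\rho^\beta[\nabla v]_\beta\leq C\bigl(\rho^{-1}\sup|v|+\sup|F|+\rho^\beta[F]_\beta+\rho\sup|h|\bigr),
\end{equation}
where the left side is taken over the concentric ball of radius $\rho/2$ \cite[Theorem 8.32]{GT}. For the Laplacian this holds for all $\rho>0$.

If $\chi\in C^{1,\beta}(\{t\geq0\})$ has bounded support and $\Delta\chi=\dv G$ for $t>0$ with bounded $G$, then
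\begin{equation}\label{S2}
[\nabla\chi]_\beta\leq C\bigl([G]_\beta+[\nabla'\chi(\cdot,0)]_\beta\bigr).
\end{equation}
This follows from the boundary estimate \cite[Section 8.11]{GT} on $B_R^+$ by scaling and letting $R\to\infty$.

\paragraph*{Hodograph transform.}
Let $(f,u)$ solve \eqref{IP}, and let $x_0\in\Gamma$ with $g(x_0)\neq0$. After a rigid motion, $x_0=0$ and $e_d$ is the inner normal there. Replacing $u$ by $u/\lambda$ and $f$ by $f(\lambda\,\cdot)/\lambda$, where $\lambda=\partial_du(0)$, we may assume $\nabla u(0)=e_d$. The equation $t=u(x)$ can then be solved for $x_d=\psi(x',t)$, with $\psi\in C^{1,\alpha}(B_R^+)$ for small $R$. Near $0$, the surface $\Gamma$ is the graph of $\psi(\cdot,0)$.

The chain rule gives $\partial_{x_d}=\psi_t^{-1}\partial_t$ and $\partial_{x_i}=\partial_i-(\psi_i/\psi_t)\partial_t$ for $i<d$. Hence, for $t>0$,
\[
\nabla u=\frac{(-\nabla'\psi,1)}{\psi_t},\qquad-\Delta u=\dv A(\nabla\psi),\qquad A(p):=\Bigl(\frac{p'}{p_d},\,-\frac{1+|p'|^2}{2p_d^2}\Bigr).
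\]
The Jacobian $A'(p)$ is symmetric, and
\begin{equation}\label{Aprime}
A'(e_d)=\mbox{Id},\qquad\partial_{p_d}A'(e_d)=-D,\qquad D:=\mbox{diag}(1,\ldots,1,3).
\end{equation}

\paragraph*{All-at-once formulation.}
Let $(\tilde f,\tilde u)$ be a second solution with the same data, normalized in the same way. Suppose that
\begin{equation}\label{contact}
\tilde f(t)-f(t)=t^{n-1}r(t)\quad\mbox{ with an integer $n\geq1$ and a smooth function $r$.}
\end{equation}
The normalization only multiplies $r(0)$ by a nonzero number. We set
\[
S(\xi,z,p):=b(x',z)\cdot\frac{(-p',1)}{p_d}+a(x',z)\cdot f(t),\qquad Q(\xi,z):=a(x',z)\cdot r(t).
\]
The two models and the observation become the system
\begin{equation}\label{aao}
\begin{aligned}
&\dv A(\nabla\psi)=S(\xi,\psi,\nabla\psi)&&\mbox{ for }t>0,\\
&\dv A(\nabla\tilde\psi)=S(\xi,\tilde\psi,\nabla\tilde\psi)+t^{n-1}Q(\xi,\tilde\psi)&&\mbox{ for }t>0,\\
&\tilde\psi=\psi,\quad\nabla\tilde\psi=\nabla\psi&&\mbox{ for }t=0 .
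\end{aligned}
\end{equation}
The boundary $\Gamma$ now enters only as the trace of an unknown. The profiles depend on the independent variable $t$ alone, so \eqref{aao} is analytic in all other arguments.

\paragraph*{Notation.}
The gradient in $x'$ is $\nabla'$, a hat denotes the Fourier transform in $x'$, and $\D$ is the open unit disc. Equations in divergence form are understood weakly. The constant $C$ may change from line to line.

\medskip

Section~\ref{sec:unique} contains the analysis of \eqref{aao} and the resulting uniqueness statements. The counterexample is constructed in Section~\ref{sec:nonunique}. In Section~\ref{sec:Tikh} we deduce that all-at-once Tikhonov regularization converges to the true profiles.

\section{Uniqueness}\label{sec:unique}

\subsection{Linear estimates}

The first two lemmas describe how fast a solution with zero Cauchy data vanishes at the boundary.

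\begin{lemma}\label{lem:point}
Let $\mu>0$ be noninteger, and let $M_0$ be a constant symmetric matrix with eigenvalues in $[\frac12,2]$. Let $B$ be the ball of radius $R$ around a point $\xi_0\in\{t=0\}$. Suppose that $v\in C^1(\overline B)$ vanishes for $t\leq0$ and that
\[
\dv(M_0\nabla v)=\dv F\quad\mbox{in }B,\qquad|F(\xi)|\leq L|\xi-\xi_0|^\mu .
\]
Then $|v(\xi)|\leq C\bigl(L+R^{-1-\mu}\sup_B|v|\bigr)|\xi-\xi_0|^{1+\mu}$ in $B$, with $C=C(d,\mu)$.
\end{lemma}

\pf By scaling we may take $\xi_0=0$ and $R=1$. Let $\ell$ be the integer with $\mu<\ell<\mu+1$, and let $E_0$ be the fundamental solution of $\dv(M_0\nabla\,\cdot)$. Denote by $T(\xi,y)$ the Taylor polynomial of degree $\ell$ of $\xi\mapsto\nabla E_0(\xi-y)$ at $\xi=0$, and put
\[
v_1(\xi):=\int_B\bigl(\nabla E_0(\xi-y)-T(\xi,y)\bigr)\cdot F(y)\,dy .
\]
For $|y|\leq2|\xi|$, the kernel is bounded by $C|\xi-y|^{1-d}+C\sum_{j\leq\ell}|\xi|^j|y|^{1-d-j}$. For $|y|>2|\xi|$, it is bounded by $C|\xi|^{\ell+1}|y|^{-d-\ell}$. Integration yields $|v_1(\xi)|\leq CL|\xi|^{1+\mu}$.

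Each $T(\cdot,y)$ solves the homogeneous equation, and therefore so does $v-v_1$. On the lower half ball, $v-v_1=-v_1=O(|\xi|^{1+\mu})$. Hence the Taylor polynomial of degree $\ell$ of the smooth function $v-v_1$ at $0$ vanishes. Interior derivative estimates now give $|v-v_1|\leq C(L+\sup|v|)|\xi|^{\ell+1}$, and the assertion follows.
\epf

\begin{lemma}\label{lem:cauchy}
Let $n\geq1$ be an integer. On $B_R^+$, let $M$ be as in \eqref{S1}, let $H\in C^\beta$, and let $c$, $c_0$ be continuous. Suppose that $\omega\in C^{1,\beta}$ satisfies
\[
\dv(M\nabla\omega)=\dv(t^nH)+c\cdot\nabla\omega+c_0\omega\ \mbox{ for }t>0,\qquad\omega=0,\ \nabla\omega=0\ \mbox{ for }t=0 .
\]
\begin{enumerate}[label=(\alph*)]
\item The field $Z:=t^{-n}\nabla\omega$ is of class $C^\beta$ on a smaller closed half ball, and $Z=(H_d/M_{dd})e_d$ for $t=0$.
\item If $R=\infty$, $M=\mbox{\rm Id}$, $c=0$, $c_0=0$ and $\omega$ has bounded support, then $[Z]_\beta\leq C[H]_\beta$ on the half space, with $C=C(d,n,\beta)$.
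\end{enumerate}
\end{lemma}

\pf (a) For $\xi_0=(x_0',0)$ near the origin, set
\[
M_0:=M(\xi_0),\qquad\kappa(\xi_0):=\frac{H_d(\xi_0)}{M_{dd}(\xi_0)},\qquad v:=\omega-\kappa(\xi_0)\frac{t^{n+1}}{n+1}.
\]
Since $\dv(\kappa(\xi_0)t^nM_0e_d)=\dv(t^nH(\xi_0))$, we have $\dv(M_0\nabla v)=\dv F$ with
\[
F=(M_0-M)\nabla\omega+t^n(H-H(\xi_0))+e_d\int_0^t(c\cdot\nabla\omega+c_0\omega)(x',s)\,ds .
\]
The functions $v$, $\nabla v$ and $F$ vanish for $t=0$. The equation therefore remains valid after extension by zero to $t<0$.

Assume that $|\nabla\omega|\leq Ct^\gamma$ near the origin for some $\gamma\in(0,n]$. This is true for $\gamma=\beta$. Then $|F|\leq C|\xi-\xi_0|^{\gamma+\beta}$. For a noninteger $\mu\in[\gamma+\beta/2,\gamma+\beta]$, Lemma~\ref{lem:point} gives
\begin{equation}\label{vdecay}
|v(\xi)|\leq C|\xi-\xi_0|^{1+\mu},
\end{equation}
uniformly for $\xi_0$ and $\xi$ in a smaller neighborhood. Choosing $\xi_0$ vertically below $\xi$, we find $|\omega|\leq Ct^{1+\min(\mu,n)}$. Estimate \eqref{S1} for $\omega$ on the ball of radius $t/2$ around $\xi$ then gives $|\nabla\omega|\leq Ct^{\min(\mu,n)}$. After finitely many repetitions we reach $\gamma=n$. One more step gives \eqref{vdecay} with $\mu=n+\beta$.

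Next we apply \eqref{S1} to
\[
\dv(M\nabla v)=\dv\Bigl(t^n\bigl(H-H(\xi_0)-\kappa(\xi_0)(M-M_0)e_d\bigr)\Bigr)+c\cdot\nabla\omega+c_0\omega
\]
on the ball of radius $t_0/2$ around $(x_0',t_0)$. The last two terms are $O(t_0^n)$ there. Since $Z-\kappa(\xi_0)e_d=t^{-n}\nabla v$, we obtain
\begin{equation}\label{whitney}
\sup|Z-\kappa(\xi_0)e_d|+t_0^\beta[Z]_\beta\leq Ct_0^\beta
\end{equation}
on the concentric ball of radius $t_0/4$.

Now take two points $\xi_1,\xi_2$ with heights $t_1\geq t_2>0$. If $|\xi_1-\xi_2|<t_1/4$, the second term in \eqref{whitney} gives $|Z(\xi_1)-Z(\xi_2)|\leq C|\xi_1-\xi_2|^\beta$. Otherwise $t_1,t_2\leq4|\xi_1-\xi_2|$, and the same bound follows from the first term and the H\"older continuity of $\kappa$.

(b) Here $|F|\leq[H]_\beta|\xi-\xi_0|^{n+\beta}$ on $\R^d$, and $v=O(|\xi|^{n+1})$ at infinity. Letting $R\to\infty$ in Lemma~\ref{lem:point} gives \eqref{vdecay} everywhere, with $\mu=n+\beta$ and the constant $C[H]_\beta$. Thus \eqref{whitney} holds with the constant $C[H]_\beta$ for all $\xi_0$ and all $t_0>0$. Since $[\kappa]_\beta\leq[H]_\beta$, we conclude as in (a).
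\epf

These decay rates suggest the spaces for the linearization of \eqref{aao}. Let $\Xc_\rho$ consist of all pairs $(\chi,\eta)$ of $C^{1,\beta}$ functions on $\{t\geq0\}$ that vanish outside $B_\rho^+$ and satisfy $\eta(\cdot,0)=0$ and $t^{-n}\nabla\eta\in C^\beta$. This is a Banach space under
\[
\|(\chi,\eta)\|_{\Xc_\rho}:=|\nabla\chi|_\rho+|t^{-n}\nabla\eta|_\rho .
\]
The support condition and the identity $\eta=t^{n+1}I_{n+1}(t^{-n}\partial_t\eta)$ give
\begin{equation}\label{lower}
|\chi|_\rho+|t^{-n}\eta|_\rho\leq C\rho\,\|(\chi,\eta)\|_{\Xc_\rho}.
\end{equation}
Let $\Yc_\rho$ consist of the pairs of distributions $(\dv G,\dv(t^nH))$ on the interior of $B_{2\rho}^+$, where $G,H\in C^\beta(B_{2\rho}^+)$. Its norm is the infimum of $|G|_\rho+|H|_\rho$ over all such representations. As a quotient by a closed subspace, it is a Banach space too.

\begin{lemma}\label{lem:model}
Let $n\geq1$, $\kappa\neq0$, and define
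\[
\mathbb{L}(\chi,\eta):=\bigl(\Delta\chi,\ \Delta\eta-\kappa\dv(t^nD\nabla\chi)\bigr).
\]
Then $\|(\chi,\eta)\|_{\Xc_\rho}\leq C\|\mathbb{L}(\chi,\eta)\|_{\Yc_\rho}$ for all $(\chi,\eta)\in\Xc_\rho$, with $C$ independent of $\rho$.
\end{lemma}

\pf Passing to $\chi(\rho\,\cdot)/\rho$ and $\eta(\rho\,\cdot)/\rho^{n+1}$, we may assume $\rho=1$. Let
$\mathbb{L}(\chi,\eta)=(\dv G_0,\dv(t^nH_0))$ on $B_2^+$. Choose a smooth cutoff $\vartheta$ with support in $\{|\xi|<2\}$ that equals $1$ near the closed unit ball, and put
\[
G:=\vartheta G_0-tI_1(\nabla\vartheta\cdot G_0)e_d,\qquad H:=\vartheta H_0-I_n(t\nabla\vartheta\cdot H_0)e_d .
\]
Since $\mathbb{L}(\chi,\eta)=\vartheta\,\mathbb{L}(\chi,\eta)$, formula \eqref{Ij} shows that
\begin{equation}\label{modelsys}
\Delta\chi=\dv G,\qquad\Delta\eta=\dv\bigl(t^n(\kappa D\nabla\chi+H)\bigr)\qquad\mbox{on all of }\{t>0\}.
\end{equation}
The fields $G$ and $H$ are bounded and vanish for $|x'|\geq2$. Moreover,
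$L:=[G]_\beta+[H]_\beta\leq C(|G_0|_1+|H_0|_1)$.

The trace $\varphi:=\chi(\cdot,0)$ is not prescribed. We recover it from the surplus boundary condition for $\eta$. For $k\in\R^{d-1}\setminus\{0\}$, consider the harmonic function $v:=e^{-ik\cdot x'-|k|t}$. As $\eta(\cdot,0)=0$, we have $\int\nabla\eta\cdot\nabla v=0$, where integrals are taken over $\{t>0\}$. The fields in the second equation of \eqref{modelsys} vanish for $t=0$, so we may test it with $v$ and get
\begin{equation}\label{test1}
\kappa\int t^nD\nabla\chi\cdot\nabla v=-\int t^nH\cdot\nabla v .
\end{equation}
Let $p$ be the polynomial with
\[
p''(s)-2p'(s)=2s^n-3ns^{n-1},\qquad p(0)=0 .
\]
Multiplication by $e^{-2s}$ and integration over $(0,\infty)$ show that
\begin{equation}\label{pprime}
p'(0)=2^{1-n}n!\neq0 .
\end{equation}
The function $\zeta:=|k|^{-n}p(|k|t)v$ vanishes for $t=0$ and satisfies
\[
\Delta\zeta=\bigl(2|k|^2t^n-3n|k|t^{n-1}\bigr)v=\dv(t^nD\nabla v).
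\]
Two integrations by parts and the first equation of \eqref{modelsys} yield
\begin{equation}\label{test2}
\int t^nD\nabla\chi\cdot\nabla v=-\int\chi\,\Delta\zeta=\int G\cdot\nabla\zeta+p'(0)|k|^{1-n}\hat\varphi(k).
\end{equation}
Combining \eqref{test1}--\eqref{test2}, we arrive at
\[
\hat\varphi(k)=\frac1{p'(0)}\int_0^\infty\Bigl(m_1(tk)\cdot\hat G(k,t)+\frac1\kappa\,m_2(tk)\cdot\hat H(k,t)\Bigr)\,dt,
\]
where
\[
m_1(k)=e^{-|k|}\Bigl(\frac{ik}{|k|}\,p(|k|),\ (p-p')(|k|)\Bigr),\qquad m_2(k)=e^{-|k|}|k|^n\Bigl(\frac{ik}{|k|},\ 1\Bigr).
\]

Let $P_j$, $j\in\mathbb{Z}$, be smooth Littlewood--Paley projections in $x'$ to $2^{j-1}\leq|k|\leq2^{j+1}$. On the annulus $\frac14\leq|k|\leq4$, each derivative of $k\mapsto m_l(2^jtk)$, $l=1,2$, is bounded by $Ce^{-2^jt/8}$. After a smooth cutoff to $2^{j-2}\leq|k|\leq2^{j+2}$, the multiplier $m_l(tk)$ thus has a convolution kernel of $L^1$ norm at most $Ce^{-2^jt/8}$. Together with $\|P_jh\|_\infty\leq C2^{-j\beta}[h]_\beta$, this gives
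\[
\|P_j\varphi\|_\infty\leq CL\,2^{-j\beta}\int_0^\infty e^{-2^jt/8}\,dt\leq CL\,2^{-j(1+\beta)}\qquad\mbox{for all }j\in\mathbb{Z}.
\]
Since $\varphi$ has compact support, the dyadic characterization of H\"older spaces implies $[\nabla'\varphi]_\beta\leq CL$. Now \eqref{S2} gives $[\nabla\chi]_\beta\leq CL$, and Lemma~\ref{lem:cauchy}(b) gives $[t^{-n}\nabla\eta]_\beta\leq CL$. Because of the support condition, these seminorms control the norm of $\Xc_1$.
\epf

\subsection{Analyticity of the boundary and identifiability}

Lemma~\ref{lem:model} is an a priori estimate and says nothing about solvability. The following form of the method of majorants shows that this suffices.

\begin{lemma}\label{lem:analytic}
Let $\Xc$, $\Yc$ be Banach spaces, and let $\mathbb{F}$ be a real analytic map from a neighborhood of $(0,0)\in\Xc\times\R^{d-1}$ to $\Yc$. Assume that $T:=\mathbb{F}_x(0,0)$ satisfies $\|Tx\|\geq c\|x\|$ with $c>0$. If $\tau\mapsto x(\tau)$ is continuous, $x(0)=0$ and $\mathbb{F}(x(\tau),\tau)=0$, then $x(\cdot)$ is real analytic near $0$.
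\end{lemma}

\pf Write $\mathbb{F}(x,\tau)=Tx-U(x,\tau)$ and $U=\sum U_{jl}$, where $U_{jl}$ is $j$-linear in $x$ and $l$-linear in $\tau$. Here $U_{00}=U_{10}=0$. From $c\|x(\tau)\|\leq C(|\tau|+\|x(\tau)\|^2)$ and continuity, we get $x(\tau)=O(|\tau|)$.

Suppose that $x(\tau)=s_N(\tau)+O(|\tau|^{N+1})$, where $s_N=\sum_{k=1}^Nx_k$ and $x_k$ is a homogeneous polynomial of degree $k$. We have just proved this for $N=0$. As $U_x(0,0)=0$, it follows that
\[
Tx(\tau)=U(s_N(\tau),\tau)+O(|\tau|^{N+2}).
\]
Thus $Tx(\tau)$ has a Taylor expansion of order $N+1$. Its coefficients lie in the range of $T$, because this range is closed. Applying the bounded inverse of $T$ on its range, we obtain the expansion of $x(\tau)$ to order $N+1$. The new term $Tx_{N+1}$ is the part of degree $N+1$ of $U(s_N(\tau),\tau)$.

By the implicit function theorem, the scalar equation $cy=\sum\|U_{jl}\|y^js^l$ has an analytic solution $y(s)=\sum_{k\geq1}y_ks^k$. Comparison of the two recursions gives $\|x_k(\tau)\|\leq y_k|\tau|^k$. Hence $x^*:=\sum x_k$ is analytic near $0$.

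The difference $x-x^*$ vanishes to infinite order at $0$. So does the analytic function $\mathbb{F}(x^*(\tau),\tau)$, which is therefore zero. Finally, for small $\tau$,
\[
c\|x(\tau)-x^*(\tau)\|\leq\|U(x(\tau),\tau)-U(x^*(\tau),\tau)\|\leq\tfrac c2\|x(\tau)-x^*(\tau)\|,
\]
so that $x=x^*$.
\epf

\begin{proposition}\label{prop:analytic}
Let $(f,u)$ and $(\tilde f,\tilde u)$ solve \eqref{IP} with the same $g$, and let \eqref{contact} hold. Then $\Gamma$ is real analytic near every point $x_0\in\Gamma$ with $g(x_0)\neq0$ and $a(x_0)\cdot r(0)\neq0$.
\end{proposition}

\pf We work with the system \eqref{aao}, in which $Q(0,0)\neq0$.

\emph{Step 1: the difference of the states.}
Put $\omega:=\tilde\psi-\psi$. Subtracting the two equations and using \eqref{Ij}, we see that $\omega$ solves the problem in Lemma~\ref{lem:cauchy}, with continuous $c$, $c_0$ and
\[
M=\int_0^1A'(\nabla\psi+s\nabla\omega)\,ds,\qquad H=I_n\bigl(Q(\cdot,\tilde\psi)\bigr)e_d .
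\]
Both $M$ and $H$ are of class $C^\alpha$, and $M(0)=\mbox{Id}$. After decreasing $R$, part (a) of the lemma gives
\begin{equation}\label{omega}
\nabla\omega=t^nZ,\quad\omega=t^{n+1}I_{n+1}Z_d,\quad Z\in C^\alpha(B_R^+),\quad Z(0)=\kappa e_d,\quad\kappa:=\frac{Q(0,0)}n\neq0 .
\end{equation}
From now on let $\beta=\alpha/2$, and let $\rho<R/2$ be small.

\emph{Step 2: a family of solutions.}
Choose a smooth function $\theta$ with support in $\{|\xi|<\rho\}$ and $\theta(0)=1$. For small $\tau\in\R^{d-1}$, the map
\[
\Theta_\tau(\xi):=(x'+\theta(\xi)\tau,\ t)
\]
is a diffeomorphism of $B_{2\rho}^+$ that preserves $t$. By \eqref{omega},
\[
x(\tau):=(\psi\circ\Theta_\tau-\psi,\ \omega\circ\Theta_\tau-\omega)\in\Xc_\rho .
\]
The fields $\nabla(\psi\circ\Theta_\tau)$ and $t^{-n}\nabla(\omega\circ\Theta_\tau)$ are bounded in $C^\alpha$ and depend continuously on $\tau$ in the supremum norm. Since $\beta<\alpha$, interpolation shows that $x(\cdot)$ is continuous in $\Xc_\rho$.

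With $J=\det\Theta_\tau'$ and $\Lambda=(\Theta_\tau')^{-1}$, define
\[
E_\tau(\phi):=\dv\bigl(J\Lambda A(\Lambda^T\nabla\phi)\bigr)-J\,S(\Theta_\tau,\phi,\Lambda^T\nabla\phi).
\]
For $(\chi,\eta)\in\Xc_\rho$, put $\phi=\psi+\chi$, $w=\omega+\eta$ and
\[
\mathbb{F}(\chi,\eta,\tau):=\Bigl(E_\tau(\phi),\ E_\tau(\phi+w)-E_\tau(\phi)-t^{n-1}J\,Q(\Theta_\tau,\phi+w)\Bigr).
\]
The transformation rule $\dv(J\Lambda\,V\circ\Theta_\tau)=J(\dv V)\circ\Theta_\tau$ and \eqref{aao} give $\mathbb{F}(x(\tau),\tau)=0$.

We claim that $\mathbb{F}$ is analytic near the origin, with values in $\Yc_\rho$. All nonlinear functions involved are smooth in $\xi$. They extend holomorphically in $(\tau,z,p)$, uniformly in $\xi$, for small $\tau$ and for $(z,p)$ in a fixed neighborhood of $(0,e_d)$. Hence they induce analytic superposition operators on the Banach algebra $C^\beta$. The mean value formula gives
\[
E_\tau(\phi+w)-E_\tau(\phi)=\int_0^1E_\tau'(\phi+sw)w\,ds=\dv(t^nH_1)+t^nh_1,
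\]
where $H_1,h_1\in C^\beta$ depend analytically on $\tau$, $\phi$, $\nabla\phi$, $t^{-n}w$ and $t^{-n}\nabla w$. The scalar terms are brought into the form required for $\Yc_\rho$ by \eqref{Ij}. This proves the claim.

\emph{Step 3: the linearization.}
Let $T$ be the derivative of $\mathbb{F}$ with respect to $(\chi,\eta)$ at the origin. We write $S_z$, $S_p$ for the derivatives of $S$ evaluated along $\psi$, and $\tilde S_z$, $\tilde S_p$, $\tilde Q_z$ for derivatives evaluated along $\tilde\psi$. Then
\begin{align*}
T_1(\chi,\eta)&=\dv\bigl(A'(\nabla\psi)\nabla\chi\bigr)-S_z\chi-S_p\cdot\nabla\chi,\\
T_2(\chi,\eta)&=\dv\bigl(A'(\nabla\tilde\psi)\nabla\eta+t^nW\nabla\chi\bigr)-t^{n-1}h,
\end{align*}
where $t^nW=A'(\nabla\tilde\psi)-A'(\nabla\psi)$ and
\[
t^{n-1}h=\tilde S_z\eta+\tilde S_p\cdot\nabla\eta+(\tilde S_z-S_z)\chi+(\tilde S_p-S_p)\cdot\nabla\chi+t^{n-1}\tilde Q_z\chi .
\]
These coefficients do not depend on $\theta$ or $\rho$. By \eqref{Aprime} and \eqref{omega}, $W\in C^\alpha$ and $W(0)=-\kappa D$. Consequently,
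\[
|A'(\nabla\psi)-\mbox{Id}|_\rho+|A'(\nabla\tilde\psi)-\mbox{Id}|_\rho+|W+\kappa D|_\rho\leq C\rho^\beta .
\]
Again by \eqref{omega}, the differences $\tilde S_z-S_z$ and $\tilde S_p-S_p$ are products of $t^n$ and $C^\alpha$ functions. Using \eqref{lower} and $|t|_\rho\leq C\rho$, we get
\[
|tI_1(S_z\chi+S_p\cdot\nabla\chi)|_\rho+|I_nh|_\rho\leq C\rho\,\|(\chi,\eta)\|_{\Xc_\rho}.
\]
Altogether, $\|T-\mathbb{L}\|_{\Xc_\rho\to\Yc_\rho}\leq C\rho^\beta$. By Lemma~\ref{lem:model}, we can fix $\rho$ so small that $T$ is bounded below.

Lemma~\ref{lem:analytic} now shows that $x(\cdot)$ is analytic. Evaluating its first component at $\xi=0$, we find that $\tau\mapsto\psi(\tau,0)$ is analytic near $0$. The graph of this function is $\Gamma$.
\epf

To draw conclusions about $f$, we introduce the set
\[
\Sigma:=\{x\in\Gamma:\ g(x)\neq0\mbox{ and $\Gamma$ is not real analytic in any neighborhood of }x\}.
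\]

\begin{assumption}\label{ass}
The vectors $a(x)$, $x\in\Sigma$, span $\R^K$.
\end{assumption}

This condition involves only the domain, the known coefficient and the data.

\begin{proposition}\label{prop:unique}
Under Assumption~\ref{ass}, any two solutions $(f,u)$ and $(\tilde f,\tilde u)$ of \eqref{IP} satisfy
\[
f^{(m)}(0)=\tilde f^{(m)}(0)\qquad\mbox{for all }m\geq0 .
\]
If $f$ and $\tilde f$ are real analytic on $I$, then $f=\tilde f$ and $u=\tilde u$.
\end{proposition}

\pf Suppose that $m$ is the first order at which the derivatives differ. By Taylor's formula, \eqref{contact} holds with $n=m+1$ and $r(0)\neq0$. Proposition~\ref{prop:analytic} implies $a(x)\cdot r(0)=0$ for all $x\in\Sigma$. This contradicts Assumption~\ref{ass}.

In the analytic case it follows that $f=\tilde f$. Then $w=\tilde u-u$ solves $\Delta w+b\cdot\nabla w+c_0w=0$ with $c_0$ locally bounded on $\Omega\cup\Gamma$, and $w$ has zero Cauchy data on $\Gamma$. We extend $w$ by zero across $\Gamma$. The unique continuation theorem \cite{Aronszajn} gives $w=0$ in the connected set $\Omega$.
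\epf

\subsection{On Assumption~\ref{ass}: Discussion, Examples, and Application}

\begin{discussion}[nonvanishing flux]\label{dis:Hopf}
Let $\partial\Omega$ be of class $C^{1,\alpha}$, and suppose that $u\not\equiv0$ vanishes on $\partial\Omega$ and that $a\cdot f(u)\geq0$. Then $u>0$ in $\Omega$ by the strong maximum principle. The boundary point lemma is valid in $C^{1,\alpha}$ domains, see \cite{AN}, and gives $g<0$ everywhere. In this case $\Sigma$ is simply the set of nonanalytic points of $\Gamma$. No sign condition on the competing solution is needed.
\end{discussion}

\begin{example}[nonanalytic boundaries]
The boundary of a stadium is of class $C^{1,1}$ and is not analytic at its four junction points. A smooth closed curve that contains a straight segment is not analytic. Neither is the boundary of a ball with an arbitrarily small localized $C^\infty$ bump. Finally, nowhere analytic functions form a residual subset of $C^\infty$, so a generic smooth boundary is nonanalytic at every point.
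\end{example}

\paragraph*{Application.}
For \eqref{straight}, Assumption~\ref{ass} means $\Sigma\neq\emptyset$. For \eqref{GS}, it means that $x_1$ takes at least two values on $\Sigma$. Proposition~\ref{prop:unique} and Discussion~\ref{dis:Hopf} thus give the following result.

\begin{corollary}\label{cor:app}
Let $\Omega$ be a bounded $C^{1,\alpha}$ domain. Consider an equilibrium $u\not\equiv0$ with analytic profiles and nonnegative right hand side.
\begin{enumerate}[label=(\alph*)]
\item For \eqref{straight} in any dimension $d\geq2$, suppose that $\partial\Omega$ is not analytic at some point. Then the flux on any boundary neighborhood of this point determines $f$ among all analytic functions on $I$, and it determines $u$.
\item For \eqref{GS}, suppose that $\partial\Omega$ is not analytic at two points with different distances from the axis. Then the flux on any boundary neighborhood of these points determines both $f_1$ and $f_2$ among all analytic functions on $I$, and it determines $u$.
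\end{enumerate}
\end{corollary}

\section{Nonuniqueness}\label{sec:nonunique}

We now show that the hypothesis in Corollary~\ref{cor:app} cannot be replaced by the requirement that $\Omega$ is not a disc. The domain is again one of the unknowns.

\begin{proposition}\label{prop:nonunique}
\begin{enumerate}[label=(\alph*)]
\item There exist a strictly convex domain $\Omega\subset\R^2$ with analytic boundary, which is not a disc, and a positive polynomial $\tilde f$ of degree two with the following property. Problem \eqref{straight} has positive solutions $u$ for $f\equiv4$ and $\tilde u$ for $\tilde f$ such that $\partial_\nu u=\partial_\nu\tilde u$ on all of $\partial\Omega$.
\item There is a domain in $\{x_1>0\}$ with the same geometric properties on which \eqref{GS} has two positive solutions with positive right hand sides and equal flux. Their profiles are $(f_1,f_2)=(0,4)$ and $(\tilde f_1,\tilde f_2)$, where $\tilde f_1$ is constant and $\tilde f_2$ has degree two.
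\end{enumerate}
\end{proposition}

\pf \emph{Step 1: a system on the disc.}
Let $\Hc$ be the space of holomorphic functions in $C^{1,\alpha}(\overline\D)$ with real Taylor coefficients, and let $\Hc_3$ be the subspace of those that are $O(z^3)$ at $0$. For small $h\in\Hc$, define a conformal map $\Phi$ by $\Phi(0)=0$ and $\Phi'=1+h$, and put $X=\mbox{Re}\,\Phi$. With small real parameters $\mu_0,\mu_1,\lambda,\varepsilon,\sigma$, let
\[
q(t):=1-6t+6t^2+\mu_0+\mu_1(1-2t),\qquad\mathcal{L}v:=\Delta v-\frac{\sigma}{1+\sigma X}\nabla X\cdot\nabla v,
\]
and consider
\begin{equation}\label{disc}
\begin{aligned}
&-\mathcal{L}v=4|\Phi'|^2&&\mbox{ in }\D,\\
&-\mathcal{L}w=|\Phi'|^2\bigl(q(v+\varepsilon w)+\lambda(X+\tfrac\sigma2X^2)\bigr)&&\mbox{ in }\D,\\
&v=w=0&&\mbox{ on }\partial\D .
\end{aligned}
\end{equation}
The parameter $\sigma$ will be the inverse major radius of the torus.

We use polar coordinates $z=\varrho e^{i\theta}$. If $h$ and all parameters vanish, then $v=1-\varrho^2$ and $w$ is radial. The linearization in $(v,w)$ at this point is triangular, with the Dirichlet Laplacian on the diagonal. Hence \eqref{disc} has a locally unique solution in $C^{3,\alpha}(\overline\D)^2$, which is even in $\theta$ and depends smoothly on $h$ and the parameters. We look for zeros of the smooth map
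\[
\Nc(h,\mu_0,\mu_1,\lambda,\varepsilon,\sigma):=-\partial_\varrho w|_{\varrho=1}\in C^{2,\alpha}_{\rm even}(\partial\D).
\]

\emph{Step 2: derivatives of $\Nc$.}
If $-\Delta y=F(\varrho)\cos k\theta$ in $\D$ and $y=0$ on $\partial\D$, Green's formula gives
\begin{equation}\label{Green}
-\partial_\varrho y|_{\varrho=1}=\cos k\theta\int_0^1F(\varrho)\varrho^{k+1}\,d\varrho .
\end{equation}
Let $h=0$ and $\lambda=\varepsilon=\sigma=0$. Then \eqref{Green} yields
\[
\Nc=\tfrac12\int_0^1q(t)\,dt=\tfrac12\mu_0,\qquad\partial_\lambda\Nc=\tfrac14\cos\theta .
\]
The derivative with respect to $h$ decouples into Fourier modes. In the direction $z^k$, the variation of $|\Phi'|^2$ is $2\varrho^k\cos k\theta$, and that of $v$ is $\frac2{k+1}\varrho^k(1-\varrho^2)\cos k\theta$. We insert these into the second equation of \eqref{disc} and substitute $t=1-\varrho^2$ in \eqref{Green}. This gives
\[
\partial_h\Nc\Bigl[\sum h_kz^k\Bigr]=\sum n_kh_k\cos k\theta,\qquad n_k=\int_0^1(1-t)^k\Bigl(q(t)+\frac{t\,q'(t)}{k+1}\Bigr)dt .
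\]
The monomials $1$, $t$, $t^2$ contribute $\frac1{k+1}$, $\frac1{(k+1)^2}$, $\frac2{(k+1)^2(k+2)}$, respectively. For $\mu_0=0$ we thus have
\begin{equation}\label{nk}
n_k(\mu_1)=\frac{(k-1)(k-2)}{(k+1)^2(k+2)}+\mu_1\frac{k-1}{(k+1)^2}.
\end{equation}
In particular, $n_2(\mu_1)=\mu_1/9$.

For $k\geq3$ we have $n_k(0)\neq0$ and $1/n_k(0)=k+7+O(1/k)$. It follows that $\partial_h\Nc(0)$ is an isomorphism from $\Hc_3$ onto the space of functions $\sum_{k\geq3}y_k\cos k\theta$ in $C^{2,\alpha}$. Indeed, $\sum y_kz^k\in C^{2,\alpha}(\overline\D)$ by Privalov's theorem. The multiplier $k$ acts as $z\partial_z$. The remainder $O(1/k)$ is square summable, so it acts as an angular convolution with an $L^2$ function and is bounded on H\"older spaces.

\emph{Step 3: bifurcation.}
For $h=0$ and $\lambda=\sigma=0$, the solution of \eqref{disc} is radial, so $\Nc$ is a constant function. By Step 2 and the implicit function theorem, this constant vanishes for $\mu_0=\mu_0^*(\mu_1,\varepsilon)$, where $\mu_0^*$ is smooth and $\mu_0^*(\mu_1,0)=0$. For $h_*=\sum_{k\geq3}h_kz^k\in\Hc_3$, the quotient
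\[
\mathcal{G}(h_*,\mu,\mu_1,\ell;s,\varepsilon,\varsigma):=\frac1s\,\Nc\bigl(s(z^2+h_*),\ \mu_0^*(\mu_1,\varepsilon)+s\mu,\ \mu_1,\ s\ell,\ \varepsilon,\ s\varsigma\bigr)
\]
therefore extends smoothly to $s=0$. By Step 2,
\[
\mathcal{G}(h_*,\mu,\mu_1,\ell;0,0,0)=\frac\mu2+\frac\ell4\cos\theta+\frac{\mu_1}9\cos2\theta+\sum_{k\geq3}n_k(\mu_1)h_k\cos k\theta .
\]
This vanishes at the origin, and its derivative there is an isomorphism from $\Hc_3\times\R^3$ onto $C^{2,\alpha}_{\rm even}(\partial\D)$. Hence $\mathcal{G}=0$ has a unique small solution $(h_*,\mu,\mu_1,\ell)$ for all small $(s,\varepsilon,\varsigma)$.

If $\varsigma=0$, the substitution $z\mapsto-z$ shows that $(h_*(-\,\cdot),\mu,\mu_1,-\ell)$ is a solution as well. By uniqueness, $\ell=0$ in this case.

\emph{Step 4: the two equilibria.}
Fix small $s,\varepsilon>0$, and set
\[
\Omega:=\Phi(\D),\qquad u:=v\circ\Phi^{-1},\qquad\tilde u:=(v+\varepsilon w)\circ\Phi^{-1}.
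\]
Since $\Nc=0$, the functions $u$ and $\tilde u$ have the same Cauchy data. For $\varsigma=0$ they solve \eqref{straight} with $f=4$ and $\tilde f=4+\varepsilon q$. The latter is positive on $\R$, because $q\geq-1$.

For $\varsigma>0$ we have $\sigma=s\varsigma>0$, and we translate $\Omega$ by $(1/\sigma,0)$. Then $x_1=1/\sigma+X$ and $X+\frac\sigma2X^2=\frac\sigma2x_1^2-\frac1{2\sigma}$. Thus $u$ and $\tilde u$ solve \eqref{GS} with the profiles
\[
(f_1,f_2)=(0,4),\qquad(\tilde f_1,\tilde f_2)=\Bigl(\frac{\varepsilon\lambda\sigma}2,\ 4+\varepsilon q-\frac{\varepsilon\lambda}{2\sigma}\Bigr).
\]
In both cases the right hand sides are $4+O(\varepsilon)$ on $\Omega$. The solutions are therefore positive, and their flux does not vanish.

The map $\Phi$ is close to the identity in $C^2$, so $\Omega$ is strictly convex. If $\Omega$ were a disc, $\Phi$ would be a M\"obius transformation with $\Phi(0)=0$, $\Phi'(0)=1$ and $\Phi''(0)=0$, hence the identity. This contradicts $\Phi'''(0)=2s\neq0$. Finally, on $\partial\Omega$ the two right hand sides differ by $\varepsilon\bigl(q(0)+\lambda(X+\frac\sigma2X^2)\bigr)\neq0$. Proposition~\ref{prop:analytic} with $n=1$ shows that $\partial\Omega$ is analytic.
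\epf

\section{Tikhonov regularization}\label{sec:Tikh}

The discretized all-at-once method of \cite[Section 2]{KN} converges along subsequences to some solution of the inverse problem. With Proposition~\ref{prop:unique}, the same argument yields convergence to the true profiles.

Let $\partial\Omega$ be of class $C^{1,\alpha}$ and let $I$ be compact. Let $\mathcal{O}\subset\mathbb{C}$ be a bounded open rectangle that contains $I$ and is symmetric about the real axis. Denote by $\Cc$ the space of bounded holomorphic maps $\mathcal{O}\to\mathbb{C}^K$ that are real on $I$, with the supremum norm, and set
\[
\Vc:=\{u\in C^{1,\alpha}(\overline\Omega):\ u|_{\partial\Omega}=0,\ u(\overline\Omega)\subseteq I\}.
\]
Let $(f^\dagger,u^\dagger)\in\Cc\times\Vc$ solve \eqref{IP}. For data with $\|g^\delta-g\|_{L^2(\Gamma)}\leq\delta$, consider
\[
T_\gamma^\delta(f,u):=\|\Delta u+b\cdot\nabla u+a\cdot f(u)\|_{H^{-1}(\Omega)}^2+\|\partial_\nu u-g^\delta\|_{L^2(\Gamma)}^2+\gamma\bigl(\|u\|_{C^{1,\alpha}}^2+\|f\|_\Cc^2\bigr).
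\]
The profiles are discretized by arbitrary nonempty sets $\Cc_N\subseteq\Cc$, with approximation error $d_N:=\mbox{dist}(f^\dagger,\Cc_N)$.

\begin{proposition}\label{prop:Tikh}
Let Assumption~\ref{ass} hold. Choose $\gamma=\gamma(\delta)>0$ and $N=N(\delta)$ such that $\gamma\to0$ and $\delta^2+d_N^2\leq C\gamma$ as $\delta\to0$. Let $(f^\delta,u^\delta)$ minimize $T_\gamma^\delta$ over $\Cc_N\times\Vc$ up to the tolerance $\gamma$. Then $f^\delta\to f^\dagger$ uniformly on $I$ and $u^\delta\to u^\dagger$ in $C^1(\overline\Omega)$.
\end{proposition}

\pf Pick $f_N\in\Cc_N$ with $\|f_N-f^\dagger\|_\Cc^2\leq d_N^2+\gamma$. Then
\[
T_\gamma^\delta(f^\delta,u^\delta)\leq T_\gamma^\delta(f_N,u^\dagger)+\gamma\leq C\gamma .
\]
Hence $(f^\delta,u^\delta)$ is bounded in $\Cc\times C^{1,\alpha}(\overline\Omega)$, and both residuals tend to zero. By the theorems of Montel and Arzel\`a--Ascoli, every sequence $\delta_j\to0$ has a subsequence along which these pairs converge in $C(I)\times C^1(\overline\Omega)$. The limit lies in $\Cc\times\Vc$ and solves \eqref{IP}. By Proposition~\ref{prop:unique}, it equals $(f^\dagger,u^\dagger)$.
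\epf

\begin{example}[polynomials and neural networks]
Let $f^\dagger$ be holomorphic near $\overline{\mathcal{O}}$. By Runge's theorem, $d_N\to0$ if $\Cc_N$ consists of the polynomials of degree at most $N$. The same holds if $\Cc_N$ consists of those shallow $\tanh$ networks with at most $N$ neurons that belong to $\Cc$. To see this, choose $c\in\R$ with $\tanh^{(j)}(c)\neq0$. The $j$-th difference quotients of $w\mapsto\tanh(wt+c)$ at $w=0$ are such networks, and they converge to $\tanh^{(j)}(c)\,t^j$ uniformly for $t\in\mathcal{O}$.
\end{example}

\section{Outlook}

We have shown that, for the straight plasma column with nonnegative current, a $C^{1,\alpha}$ cross section can fail to identify an analytic profile only if its whole boundary is analytic. Such failures do occur away from the disc. In the toroidal case, two nonanalytic boundary points at different radii separate the pressure profile from the poloidal current.

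We have not classified the exceptional analytic domains. In particular, our results do not decide whether a given ellipse is one of them. For profiles that are only smooth, Proposition~\ref{prop:unique} yields the Taylor series at the edge value, and their identifiability on the whole range of the state remains open.

The proof gives no stability estimate. It would be interesting to relate the radius of analyticity in Proposition~\ref{prop:analytic} to the order of contact of the two profiles, as a first step towards convergence rates in Proposition~\ref{prop:Tikh}.

\end{document}
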